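\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref,indentfirst}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\clA}{\mathcal A}\newcommand{\clB}{\mathcal B}
\newcommand{\clG}{\mathcal G}\newcommand{\clH}{\mathcal H}
\newcommand{\clP}{\mathcal P}\newcommand{\clX}{\mathcal X}
\newcommand{\clY}{\mathcal Y}
\newcommand{\bbE}{\mathbb E}\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\mathrm{Tr}}\newcommand{\sfS}{\mathsf S}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\state}[1]{|#1\rangle\langle #1|}
\newcommand{\co}{\omega^{\mathrm{co}}}

\title{Exponential Parallel Repetition Fails for\\ Two Entangled Provers in Three Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Parallel repetition is now known to reduce the value of every one-round game with two entangled provers exponentially. We show that this does not extend to games with several rounds, even when all messages are classical and the verifier fixes all its questions in advance. We give an explicit three-round game $G$ with
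\[ \omega^*(G)<1 \qquad\text{and}\qquad \omega^*(G^n)=\Omega(1/\sqrt n), \]
where $\omega^*$ is the entangled value and $G^n$ is the $n$-fold parallel repetition. With classical provers, every game of this kind has exponential decay.

With more rounds, polynomial decay fails too. For each $k\ge3$ we give a $(k+1)$-round game of value below $1$ whose repeated value is at least the largest density of a subset of $[k]^n$ without a combinatorial line. Thus for every $\gamma>0$ some fixed two-prover game decays no faster than $\exp(-O((\log n)^\gamma))$.

We also show that anchoring restores exponential decay. Suppose an $r$-round game has value $1-\eps$, and the questions of one prover are cut off at each round with probability $\zeta$. Then the repeated value is $\exp(-\Omega(\zeta^2\eps^5n/(r^4L)))$, where $L$ is the answer length. This extends the one-sided anchoring theorem of Jain and Kundu to any number of rounds.
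\end{abstract}

\section{Introduction}
If one instance of a task cannot be carried out with certainty, must the chance of carrying out $n$ independent instances be exponentially small in $n$? For two-prover games, a positive answer is called a \emph{parallel repetition theorem}. In such a game a verifier questions two provers, Alice and Bob, who cannot communicate, and decides from their answers whether they win. Repeating a game in parallel adds neither provers nor rounds, and this makes it the standard way to reduce the error of a proof system.

For classical provers and one round, exponential decay was proved by Raz \cite{Raz98}, with a simpler proof by Holenstein \cite{Hol09}. For entangled provers it was first obtained under conditions such as independent questions \cite{JPY14}, anchoring on both sides \cite{BVY17}, and anchoring on one side \cite{JK20}. Yuen \cite{Yue16} proved polynomial decay for all one-round games. In 2026 the conditions were removed: OpenAI \cite{OAI26} proved exponential decay for every one-round game with two entangled provers, and Song \cite{Son26} improved the rate to match Holenstein's (see also Jain \cite{Jai26}). Also in 2026, exponential decay was proved for any number of classical provers \cite{Gem26,Mit26}.

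In this paper the two provers are questioned over several rounds. The verifier must be restricted for the problem to be meaningful. If its questions could depend on earlier answers, it could act as a noisy channel from Alice to Bob, and block coding would let even classical provers win almost surely in $G^n$ while erring in $G$. We therefore consider \emph{oblivious} verifiers, which sample all questions before the game begins and reveal them round by round. Nothing one prover says ever reaches the other.

For classical provers, exponential decay holds for all oblivious games. Indeed, each pair of a prover and a round can be treated as a separate player who sees that prover's questions so far. This identification commutes with repetition, so \cite{Gem26} applies. Together with \cite{OAI26}, this suggests that all oblivious games with two entangled provers should decay exponentially. We show that they do not.

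The earlier failures of parallel repetition that we know of concern other models: computationally bounded provers \cite{BIN97}, three non-signalling players \cite{HY19}, and multi-round protocols with quantum messages \cite{BMZ26}.

\subsection{Our results}
All games below have two provers, finite classical messages and an oblivious verifier. We write $\omega^*(G)$ for the entangled value, and $\co(G)\ge\omega^*(G)$ for the commuting-operator value.

\begin{theorem}\label{thm:three}
There is a three-round game $G$ with $\co(G)<1$ and $\omega^*(G^n)=\Omega(1/\sqrt n)$.
\end{theorem}

In this game each prover gives only one answer that the verifier reads. Deleting the messages that a prover receives after that answer leaves a one-round game with the same value, and this game decays exponentially by \cite{OAI26}. So the failure is caused by messages that are useless in a single copy.

More rounds give slower decay. A \emph{combinatorial line} in $[k]^n$ consists of $k$ words that agree outside a nonempty set of positions, the $j$-th word being equal to $j$ throughout that set. Let $\delta_k(n)$ be the largest density of a subset of $[k]^n$ containing no such line.

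\begin{theorem}\label{thm:dhj}
For every $k\ge3$ there are a $(k+1)$-round game $G_k$ with $\co(G_k)<1$ and a constant $C_k$ such that, for all $n\ge2$,
\[ \omega^*(G_k^n)\ \ge\ \delta_k(n)\ \ge\ \exp\left(-C_k(\log n)^{1/\lceil\log_2k\rceil}\right). \]
\end{theorem}

Thus already for four rounds the repeated value can be $n^{-o(1)}$, and no analogue of Yuen's polynomial bound holds. Moreover, the mere statement that $\omega^*(G^n)\to0$ for all oblivious two-prover games of value below $1$ would imply the density Hales--Jewett theorem \cite{FK91}.

Our last result says that a small change to the game restores exponential decay. Let $G$ have $r$ rounds and let $0<\zeta\le1/(2r)$. In the \emph{anchored game} $G_\zeta$, the verifier also picks $\tau\in\{0,\dots,r\}$, giving probability $\zeta$ to each value below $r$. It replaces Bob's questions after round $\tau$ by a new symbol $\perp$, and it accepts automatically if $\tau<r$. Alice's questions are unchanged. If $\omega^*(G)=1$ then $\omega^*(G_\zeta)=1$.

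\begin{theorem}\label{thm:anchor}
Let $G$ be an $r$-round game with $\omega^*(G)=1-\eps$. Let $\clA,\clB$ be the sets of complete answer sequences, and let $L=\max\{1,\ln(|\clA||\clB|)\}$. For an absolute constant $c>0$ and all $n\geq 1$,
\[ \omega^*(G_\zeta^n)\le\exp\left(-\frac{c\,\zeta^2\eps^5n}{r^4L}\right). \]
\end{theorem}

For $r=1$ this is the one-sided anchoring transformation of Jain and Kundu \cite{JK20}, with their rate. In one round the transformation has turned out to be unnecessary for exponential decay. Theorem \ref{thm:three} shows that from three rounds on it cannot be omitted. The idea of stopping at a random round was introduced by Haitner \cite{Hai09} for interactive arguments.

We do not settle the case of two rounds, or that of three provers and one round. Nor do we know whether $\omega^*(G^n)$ always tends to zero when $\omega^*(G)<1$.

\subsection{Proof overview}
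The game of Theorem \ref{thm:three} uses two independent bits $x,y$. In round one, Alice learns $x$ and Bob learns $y$. In round two, both learn $z=x\wedge y$. In round three, both learn everything. By choosing when to ask for the value of an observable, the verifier controls what the observable may depend on. In this way it forces the provers to hold four $\pm1$-valued observables: $a$, used when $x=1$; $b$, used when $y=1$; $c$, used when $z=0$; and $d$, always available. Each value of $(x,y)$ then tests one relation:
\begin{equation}\label{eq:four}
11:\ (ba)^2=d,\qquad 10:\ (ac)^2=1,\qquad 01:\ (bc)^2=1,\qquad 00:\ (cd)^2=-1.
\end{equation}
These relations are inconsistent. If $c$ commutes with $a$ and with $b$, then it commutes with $d$.

The contradiction uses a triple of values $x=1$, $y=1$, $z=0$ that occur together in pairs but never all at once. In the repeated game, $x,y,z$ become subsets of $[n]$, and the observables of copy $i$ may depend on these entire subsets. The provers bet that $|x\cap y|$ equals a fixed number $\ell$, and the bet succeeds with probability $\Omega(1/\sqrt n)$. On such inputs the troublesome triples disappear. If $|z|=\ell$, $i\notin z$, and both $x$ and $y$ contain $z\cup\{i\}$, then $|x\cap y|>\ell$. We give an explicit matrix construction showing that there is no other obstruction. The provers therefore win every copy whenever the bet succeeds.

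For Theorem \ref{thm:dhj}, we replace $(ba)^2$ by an iterated commutator, arranged so that the troublesome configurations are combinatorial lines. This requires $k$ observables that depend on $k$ different pieces of the input. Two provers cannot be shown these pieces in the required isolation. We get around this by sometimes sending decoy questions, and by expressing each observable as a commutator of two others.

Line-free sets have been linked to classical parallel repetition by Verbitsky \cite{Ver96} and by H\k{a}z{\l}a, Holenstein and Rao \cite{HHR16}; the lower bounds of the latter use games that grow with $n$. Austin, Eisner and Tao \cite{AET11} used Behrend-type sets to show that multiple recurrence can fail for noncommuting operators. Our commutator test is a variant of the Mermin--Peres square \cite{Mer90}, analysed as in \cite{CLS17}.

For Theorem \ref{thm:anchor}, we condition on winning some copies and extract a strategy for one further copy, following \cite{Raz98,Hol09}. We use the resolvent purification of \cite{OAI26}. The new difficulty is that the extracted measurements may look at future questions. We show that they do so only slightly, and we then round them to measurements that can be performed round by round.

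\section{Preliminaries}
\subsection{Quantum information and combinatorics}
Entropies use natural logarithms. An \emph{involution} is a self-adjoint unitary. For a vector $\ket\psi$ we write $\psi=\state\psi$, and $\sfS(\cdot\Vert\cdot)$ denotes relative entropy. We use strong subadditivity, Uhlmann's theorem, and the following standard facts.

\begin{fact}\label{fact:qi}
For states $\rho,\sigma$ we have $\Vert\rho-\sigma\Vert_1^2\le2\sfS(\rho\Vert\sigma)$, and $\rho\le\lambda\sigma$ implies $\sfS(\rho\Vert\sigma)\le\ln\lambda$. For all positive semidefinite $\rho,\sigma$ we have $\Vert\sqrt\rho-\sqrt\sigma\Vert_2^2\le\Vert\rho-\sigma\Vert_1$. For all vectors, $\Vert\psi-\phi\Vert_1\le(\Vert\ket\psi\Vert+\Vert\ket\phi\Vert)\,\Vert\ket\psi-\ket\phi\Vert$.
\end{fact}

\begin{fact}[\cite{Ran61}]\label{fact:rankin}
For $k\ge3$ and $M\ge2$, some subset of $[M]$ of density $\exp(-O_k((\log M)^{1/\lceil\log_2k\rceil}))$ contains no nonconstant $k$-term arithmetic progression.
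\end{fact}

\subsection{Entangled games}
An \emph{$r$-round game} has finite question sets $\clX=\prod_{t=1}^r\clX_t$ and $\clY=\prod_t\clY_t$, finite answer sets $\clA=\prod_t\clA_t$ and $\clB=\prod_t\clB_t$, a distribution $\mu$ on $\clX\times\clY$, and a predicate on $\clX\times\clY\times\clA\times\clB$. The verifier samples $(x,y)\sim\mu$. In round $t$ it sends $x_t$ and $y_t$, and receives $a_t$ and $b_t$. The provers win if the predicate holds. In $G^n$ the verifier runs $n$ independent copies, with round $t$ of all copies taking place together, and the provers must win every copy.

A strategy consists of a finite-dimensional bipartite state and, for each prover, a local quantum instrument for each round, chosen according to that prover's history. The supremum of the winning probability is $\omega^*(G)$. Alice's instruments compose to POVMs $\{A^x_a\}_a$, which we call \emph{causal}. For a prefix $\alpha$ of length $t$, write $A^x_\alpha=\sum_{a:\,a_{\le t}=\alpha}A^x_a$. For causal POVMs this operator depends on $x$ only through $x_{\le t}$. The value $\co(G)$ is defined in the same way, except that the provers act on one arbitrary Hilbert space by mutually commuting operators.

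\begin{fact}[see \cite{Fri12}]\label{fact:attain}
The commuting-operator value of a one-round game is attained by a pure state and projective measurements.
\end{fact}

\section{Proof of the lower bounds}
\subsection{Games from commutator relations}
\begin{definition}
A \emph{commutator system} with $r$ rounds consists of the following.
\begin{itemize}
\item A distribution with finite support $Q$ on $r$-tuples $w$, called \emph{contexts}.
\item Finitely many variables. Each variable $v$ has a nonempty set $K_v\subseteq Q$ of contexts in which it is \emph{present}, and a pair of \emph{deadlines} $(s_v,t_v)\in[r]^2$. It is \emph{local} if $|K_v|=1$ and its deadlines are $(r,r)$.
\item For each context, a finite list of relations $(gh)^2=e$. Here $g,h$ are variables present in that context, and $e$ is either such a variable or one of $\pm1$.
\end{itemize}
Join two contexts of $K_v$ if they agree in their first $s_v$ entries or in their last $t_v$ entries. The system is \emph{connected} if this graph is connected for every $v$. A \emph{solution} assigns to each variable an involution on a common nonzero Hilbert space, so that the relations of all contexts hold.
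\end{definition}

To obtain a game, replace each relation $(gh)^2=e$ by the six \emph{equations}
\begin{equation}\label{eq:square}
\begin{aligned}
g\,g'\,m_1&=1,& h\,h'\,m_2&=1,& m_3m_4m_5&=1,\\
g\,h'\,m_3&=1,& g'\,h\,m_4&=1,& m_1m_2m_5&=e,
\end{aligned}
\end{equation}
in which $g',h',m_1,\dots,m_5$ are new local variables. The verifier samples a context $w$. It sends the entries of $w$ to Alice from left to right, and to Bob from right to left, one entry per round. It also runs a test chosen uniformly from the following list, attaching each query to the message of the indicated round.
\begin{itemize}
\item For a variable $v$ present in $w$: ask for a value of $v$ in $\{\pm1\}$, from Alice in round $s_v$ and from Bob in round $t_v$. Accept if the values agree.
\item For an equation of $w$ and a variable $v$ in it: ask Alice in round $r$ for the values of all variables in the equation, and ask Bob in round $t_v$ for the value of $v$. Accept if Alice's values satisfy the equation and agree with Bob's.
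\end{itemize}
All other answers are ignored. If the list is empty, the verifier accepts. This verifier is oblivious.

\begin{lemma}\label{lem:sound}
If a connected commutator system has no solution, then its game has $\co<1$.
\end{lemma}
\begin{proof}
The POVM producing a prover's one relevant answer depends only on the messages received up to that answer. So $\co$ is at most the value of the one-round game whose questions are these initial segments. Suppose that value is $1$, and take a perfect projective strategy with state $\ket\psi$ by Fact \ref{fact:attain}.

For $w\in K_v$, let $A^w_v$ and $B^w_v$ be the observables that the provers measure when asked for $v$. The first test gives $A_v^w\ket\psi=B_v^w\ket\psi$. The left side depends only on the first $s_v$ entries of $w$, and the right side only on the last $t_v$ entries. By connectedness, this vector does not depend on $w\in K_v$.

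Let $\clH_0$ be the closure of the set of vectors $A\ket\psi$, with $A$ in the algebra generated by Alice's measurements. Since $B_v^wA\ket\psi=AA_v^w\ket\psi$, the operator $B^w_v$ preserves $\clH_0$, and its restriction does not depend on $w$. Call this restriction $v$.

Write an equation as $v_1\cdots v_l=\sigma$, with $\sigma=\pm1$. Alice's measurement for it gives commuting observables $A_1,\dots,A_l$ with $A_j\ket\psi=v_j\ket\psi$ and $A_1\cdots A_l\ket\psi=\sigma\ket\psi$. Hence $v_1\cdots v_l\ket\psi=A_l\cdots A_1\ket\psi=\sigma\ket\psi$, and the same holds for every order of the factors. As Bob's operators commute with Alice's, these identities extend from $\ket\psi$ to all of $\clH_0$. So the variables of each equation commute and satisfy it. From \eqref{eq:square} we get
\[ e=m_1m_2m_3m_4=(gg')(hh')(h'g)(g'h)=gg'hgg'h=(gh)^2, \]
because $g'$ commutes with $g$ and $h$. Thus we have a solution on $\clH_0$.
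\end{proof}

We view the contexts of $n$ copies as the columns $W(1),\dots,W(n)$ of an $r\times n$ array $W$. In round $t$, Alice knows the first $t$ rows of $W$ and Bob knows the last $t$ rows, whichever tests were chosen.

\begin{lemma}\label{lem:complete}
Let $\clG\subseteq Q^n$. Suppose that for each $i\in[n]$ there are real symmetric involutions $M_i(v,W)$, all of one finite size, defined whenever $W\in\clG$ and $W(i)\in K_v$, such that:
\begin{enumerate}
\item[(i)] $M_i(v,W)$ is determined by the first $s_v$ rows of $W$, and also by the last $t_v$ rows;
\item[(ii)] for each $W\in\clG$, the matrices satisfy every relation $(gh)^2=e$ of $W(i)$, and the matrix of $e$ commutes with those of $g$ and $h$.
\end{enumerate}
Then the game of the system has $\omega^*(G^n)\ge\Pr[W\in\clG]$.
\end{lemma}
\begin{proof}
Add one qubit to the space of copy $i$. For a relation $(gh)^2=e$, let $g'$ flip this qubit, and let $h'=\state0\otimes1+\state1\otimes e$. Then $g',h'$ commute with $g,h,e$, and
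\[ gh=e\,hg,\qquad g'h'=e\,h'g'. \]
Put $m_1=gg'$, $m_2=hh'$, $m_3=gh'$ and $m_4=g'h$. The displayed identities show that $m_1$ commutes with $m_2$, that $m_3$ commutes with $m_4$, and that $m_3m_4=e\,m_1m_2$. Put $m_5=m_3m_4$. Each equation of \eqref{eq:square} now holds, and its entries are commuting real symmetric involutions.

The provers share a separate maximally entangled state for each copy. When queried in copy $i$, a prover measures the corresponding matrices on his or her half of the $i$-th state. If $W\in\clG$, then by (i) the prover knows these matrices at the time of the query. Each half is measured at most once, and equal real symmetric observables on the two halves give equal outcomes. Hence all $n$ tests are passed when $W\in\clG$.
\end{proof}

\subsection{The matrix construction}
\begin{lemma}\label{lem:gadget}
Let $m\ge2$, let $\Omega_1,\dots,\Omega_m$ be finite sets, and let $\clP\subseteq\Omega_1\times\dots\times\Omega_m$. There are real symmetric involutions, on one finite-dimensional space,
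\begin{itemize}
\item $D$,
\item $G_{s,\omega}$ for $s\in[m]$ and $\omega\in\Omega_s$,
\item $C_B$ for each box $B=B_1\times\dots\times B_m\subseteq\prod_s\Omega_s$ disjoint from $\clP$,
\end{itemize}
with the following properties.
\begin{enumerate}
\item[(i)] For each $s$, the matrices $G_{s,\omega}$ commute with one another. So do the matrices $C_B$.
\item[(ii)] For $p\in\clP$, set $H_1=G_{1,p_1}$ and $H_j=(G_{j,p_j}H_{j-1})^2$ for $2\le j\le m$. Then $H_j$ is a real symmetric involution commuting with $G_{j,p_j}$ and $H_{j-1}$, and $H_m=D$.
\item[(iii)] $C_B$ anticommutes with $D$, and commutes with $G_{s,\omega}$ whenever $\omega\in B_s$.
\end{enumerate}
\end{lemma}
\begin{proof}
The basis vectors are the assignments to a bit $o$ and to bits $\tau_{p,s},\theta_{p,s}$, for $p\in\clP$ and $2\le s\le m$. Over $\mathbb F_2$, with all indices running from $2$ to $m$, define
\[ P_p=o\prod_s\tau_{p,s}+\sum_s\theta_{p,s}\prod_{s'\ne s}\tau_{p,s'}. \]
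Let $D$ be the diagonal matrix $(-1)^o$. Let $G_{1,\omega}$ be the diagonal matrix $(-1)^{\sum_{p:\,p_1=\omega}P_p}$. For $s\ge2$, let $G_{s,\omega}$ flip all the bits $\tau_{p,s}$ with $p_s=\omega$.

Given $B$, choose for each $p\in\clP$ an index $s(p)$ with $p_{s(p)}\notin B_{s(p)}$. Let $C_B$ flip $o$ and, for every $p$ with $s(p)\ge2$, add $\tau_{p,s(p)}$ to $\theta_{p,s(p)}$. Property (i) is immediate.

For (ii), let $\partial_s$ denote the formal derivative of $P_q$ in $\tau_{q,s}$. Since $P_q$ is multilinear, flipping $\tau_{q,s}$ adds $\partial_sP_q$ to it. By induction, $H_j$ is the diagonal sign matrix with exponent
\[ \sum_{q\in\clP:\ q_1=p_1,\dots,q_j=p_j}\partial_2\cdots\partial_jP_q. \]
For $j\ge2$ this exponent involves no bit $\tau_{q,j}$, so $H_j$ commutes with $G_{j,p_j}$. It commutes with $H_{j-1}$ because both are diagonal. For $j=m$ only $q=p$ remains, and $\partial_2\cdots\partial_mP_p=o$.

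For (iii), $C_B$ flips $o$ and so anticommutes with $D$. Let $\omega\in B_1$. Every $p$ with $p_1=\omega$ has $s(p)\ge2$. Under $C_B$, the changes in $o$ and in $\theta_{p,s(p)}$ each add $\prod_s\tau_{p,s}$ to $P_p$, so $P_p$ is unchanged. Hence $C_B$ commutes with $G_{1,\omega}$. Finally, let $s\ge2$ and $\omega\in B_s$. Every bit $\tau_{p,s}$ flipped by $G_{s,\omega}$ has $s\ne s(p)$, and $C_B$ neither reads nor changes such a bit.
\end{proof}

\subsection{Three rounds}
\begin{proof}[Proof of Theorem \ref{thm:three}]
The context is $w=(x,z,y)$, where $x,y$ are independent uniform bits and $z=x\wedge y$. The relations are those in \eqref{eq:four}, and the variables are as follows.
\begin{center}
\begin{tabular}{c|cccc}
variable & $a$ & $b$ & $c$ & $d$\\\hline
present when & $x=1$ & $y=1$ & $z=0$ & always\\
deadlines & $(1,3)$ & $(3,1)$ & $(2,2)$ & $(1,1)$
\end{tabular}
\end{center}
The graphs of $a$, $b$ and $d$ are clearly connected. That of $c$ is the path $(1,0,0)$, $(0,0,0)$, $(0,0,1)$. In a solution, $c$ would commute with $a$ and $b$, hence with $d=(ba)^2$, contradicting $(cd)^2=-1$. So $\co(G)<1$ by Lemma \ref{lem:sound}.

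In $G^n$, regard the three rows $x,z,y$ as subsets of $[n]$. Put $\ell=\lfloor n/4\rfloor$, and let $\clG$ be the event $|x\cap y|=\ell$. Since $|x\cap y|$ is binomial with parameters $n$ and $1/4$, this event has probability $\Omega(1/\sqrt n)$.

Fix $i$. Apply Lemma \ref{lem:gadget} with $m=2$, with $\Omega_1=\Omega_2$ the family of subsets containing $i$, and with
\[ \clP=\{(x,y)\in\Omega_1\times\Omega_2:\ |x\cap y|=\ell\}. \]
For $z$ with $|z|=\ell$ and $i\notin z$, consider the box
\[ B(z)=\{x\in\Omega_1:x\supseteq z\}\times\{y\in\Omega_2:y\supseteq z\}. \]
It is disjoint from $\clP$, since its pairs have $|x\cap y|\ge\ell+1$. Assign
\[ a\mapsto G_{1,x},\qquad b\mapsto G_{2,y},\qquad c\mapsto C_{B(z)},\qquad d\mapsto D. \]
These assignments respect the deadlines. Suppose $W\in\clG$. If $i\in x\cap y$, then $(x,y)\in\clP$, and Lemma \ref{lem:gadget}(ii) gives the first relation of \eqref{eq:four}. Otherwise $i\notin z$. Both $x$ and $y$ contain $z$, so Lemma \ref{lem:gadget}(iii) gives whichever of the other three relations is tested. Lemma \ref{lem:complete} completes the proof.
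\end{proof}

\subsection{More rounds}
\begin{proof}[Proof of Theorem \ref{thm:dhj}]
For $s<k$, let $\pi_s:[k]\to[k-1]$ send $k$ to $s$ and fix every other symbol. Let $\pi_k:[k]\to\{0,1\}$ be the indicator of $k$. We apply these maps to words letter by letter.

\medskip\noindent\textbf{The system.}
Choose $j$ uniformly from $\{0,1,\dots,k\}$. The context is $w=(w_0,w_1,\dots,w_k)$, defined as follows.
\begin{itemize}
\item If $j\ge1$, the context is \emph{real of type $j$}. It has $w_0=1$ and $w_s=\pi_s(j)$ for $s\in[k]$.
\item If $j=0$, the context is a \emph{decoy}. It has $w_0=0$, and each $w_s$ is independent and uniform in the range of $\pi_s$.
\end{itemize}
Two variables $u,d$ are present in the real contexts and have deadlines $(1,k+1)$. For $s\in[k]$, a variable $v_s$ has deadlines $(s+1,k+1-s)$. It is present when $w_s=s$ if $s<k$, and when $w_k=0$ if $s=k$. Thus $v_1,\dots,v_{k-1}$ are present in type $k$, while $v_s$ and $v_k$ are present in type $s<k$.

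Decoys have no relations. The relations of the real contexts use local variables $g_s,h_s$, with separate copies for each context:
\begin{align*}
\text{type }s<k:\quad&(uv_s)^2=g_s,\quad(uv_k)^2=g_k,\quad(g_sg_k)^2=1,\quad(g_kd)^2=-1;\\
\text{type }k:\quad&(uv_s)^2=g_s\ \ (1\le s<k),\qquad(g_sh_{s-1})^2=h_s\ \ (2\le s<k).
\end{align*}
In the last line, $h_1$ stands for $g_1$ and $h_{k-1}$ stands for $d$.

\medskip\noindent\textbf{The single game.}
All real contexts share their first entry, so the graphs of $u$ and $d$ are connected. For $v_s$, Alice's deadline reveals $w_0,\dots,w_s$, and Bob's reveals $w_s,\dots,w_k$. A real context is joined to the decoy with the same $w_1,\dots,w_k$. Any two decoys with the same $w_s$ are linked by first changing the entries to the left of $w_s$, and then those to its right. So the system is connected.

In a solution, every copy of $g_s$ equals $(uv_s)^2$. Hence $g_k$ commutes with $g_1,\dots,g_{k-1}$, and so with $d$, which is a word in them. This contradicts $(g_kd)^2=-1$. By Lemma \ref{lem:sound}, $\co(G_k)<1$.

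\medskip\noindent\textbf{The repeated game.}
For each $N\subseteq[n]$, fix a line-free set $\Lambda_N\subseteq[k]^N$ of maximum density. Given $W$, let $N$ be the set of real copies, which is determined by the first row, and let $p\in[k]^N$ list their types. Let $\clG$ be the event $p\in\Lambda_N$. Given $N$, the word $p$ is uniform. Also $\delta_k$ is nonincreasing, since every slice of a line-free set is line-free. So $\Pr[\clG]\ge\delta_k(n)$.

Fix $i$. Apply Lemma \ref{lem:gadget} with $m=k-1$. Let each $\Omega_s$ consist of the pairs $(N,\omega)$ with $i\in N\subseteq[n]$ and $\omega\in[k-1]^N$, and let
\[ \clP=\left\{\big((N,\pi_s(p))\big)_{s<k}:\ i\in N,\ p\in\Lambda_N,\ p_i=k\right\}. \]
For $N\ni i$ and $\kappa\in\{0,1\}^N$, let $B(N,\kappa)$ be the box with sides
\[ B_s(N,\kappa)=\{(N,\pi_s(q)):\ q\in\Lambda_N,\ q_i=s,\ \pi_k(q)=\kappa\}. \]

We claim that this box is disjoint from $\clP$. Otherwise there are $p,q^1,\dots,q^{k-1}\in\Lambda_N$ with
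\[ p_i=k,\qquad q^s_i=s,\qquad\pi_s(q^s)=\pi_s(p),\qquad\pi_k(q^s)=\kappa\qquad(s<k). \]
Consider a position $l\in N$.
\begin{itemize}
\item Suppose $p_l=k$. Then $q^s_l\in\{s,k\}$. So $q_l^s=k$ for all $s$ if $\kappa_l=1$, and $q_l^s=s$ for all $s$ if $\kappa_l=0$.
\item Suppose $p_l=t<k$. Then $q^s_l=t$ for every $s\ne t$. Such an $s$ exists because $k\ge3$, so $\kappa_l=0$. As $q^t_l\in\{t,k\}$, this forces $q^t_l=t$ too.
\end{itemize}
Thus $q^1,\dots,q^{k-1},p$ form a combinatorial line whose varying positions include $i$. This contradicts the choice of $\Lambda_N$ and proves the claim. Write $G_{k,(N,\kappa)}=C_{B(N,\kappa)}$.

We would like to assign $G_{s,(N,W_s|_N)}$ to $g_s$, where $W_s$ is the row of entries $w_s$. This matrix depends on both $N$ and $W_s$, whereas Bob does not know $N$ when asked for $v_s$. To separate the two dependences, add a qubit $\rho_N$ for every $N\ni i$. Let $U_N$ flip $\rho_N$, and let
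\[ V_s(W_s)=\sum_\rho\state\rho\otimes\prod_{N'\ni i}\left(G_{s,(N',W_s|_{N'})}\right)^{\rho_{N'}}. \]
The factors commute by Lemma \ref{lem:gadget}(i). So $V_s(W_s)$ is a real symmetric involution, and
\[ (U_NV_s(W_s))^2=G_{s,(N,W_s|_N)}, \]
where the right side commutes with both $U_N$ and $V_s(W_s)$.

Assign $u\mapsto U_N$, $d\mapsto D$, $v_s\mapsto V_s(W_s)$ and $g_s\mapsto G_{s,(N,W_s|_N)}$. In type $k$, assign to $h_s$ the matrix $H_s$ of Lemma \ref{lem:gadget}(ii). These assignments respect the deadlines. Now suppose $W\in\clG$ and copy $i$ is real, so that $W_s|_N=\pi_s(p)$ for all $s$.
\begin{itemize}
\item If $p_i=k$, the remaining relations hold by Lemma \ref{lem:gadget}(ii).
\item If $p_i=s<k$, then $(N,\pi_s(p))\in B_s(N,\pi_k(p))$, and they hold by Lemma \ref{lem:gadget}(iii).
\end{itemize}
Lemma \ref{lem:complete} gives $\omega^*(G_k^n)\ge\delta_k(n)$.

\medskip\noindent\textbf{The density bound.}
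This part is known \cite{Pol10}, and we recall a short argument. Along a line, the sums of the letters form a nonconstant $k$-term progression. By Chebyshev's inequality, the sum of a uniform word lies with probability at least $3/4$ in a fixed interval of $M=O(k\sqrt n)$ integers. Let $S\subseteq[M]$ be given by Fact \ref{fact:rankin}. Fewer than $2M$ translates of $S$ meet the interval, and they cover each of its points $|S|$ times. So some translate contains the sum with probability at least $3|S|/(8M)$. The words whose sum lies in that translate contain no line.
\end{proof}

\section{Proof of the anchored repetition theorem}
We first give two tools. The first is the resolvent purification of \cite{OAI26} (see also the account in \cite{Jai26}), which we prove for completeness. For $E\ge0$ on a finite-dimensional space $\clH$, define $\Gamma(E):\clH\to L^2((0,\infty);\clH)$ by
\[ (\Gamma(E)v)(u)=E(E+u)^{-1}v. \]
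Then $\Gamma(E)^\dagger\Gamma(E)=E$, so $\Gamma(E)$ is $E^{1/2}$ followed by a partial isometry. We use only finitely many operators $E$, so all ranges lie in one finite-dimensional subspace. Let $\varphi(t)=t\ln t$.

\begin{lemma}\label{lem:res}
If $E\ge0$ is a random operator with finitely many values and mean $\bar E$, then
\[ \bbE\,(\Gamma(E)-\Gamma(\bar E))^\dagger(\Gamma(E)-\Gamma(\bar E))\le\bbE\,\varphi(E)-\varphi(\bar E). \]
\end{lemma}
\begin{proof}
Put $\Delta=E-\bar E$, $T=(E+u)^{-1}$ and $\bar T=(\bar E+u)^{-1}$. At the point $u$, the difference of the two maps is the Hermitian operator $u\bar T\Delta T$. Since $uT^2\le T$, its square is at most
\[ u\,\bar T\Delta T\Delta\bar T=u\,(T-\bar T+\bar T\Delta\bar T), \]
whose mean is $u(\bbE T-\bar T)$. Now integrate over $u$, using $\int_0^Uu(t+u)^{-1}du=U-t\ln U+\varphi(t)+o(1)$. The constant and linear terms cancel.
\end{proof}

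The second tool makes an almost causal measurement exactly causal.

\begin{lemma}\label{lem:round}
Let $\ket\phi$ be a bipartite vector, not necessarily normalized, and let $x\in\clX$ be random. Let $\{A^x_a\}$ be arbitrary POVMs on the first system, and put $\rho^x_a=\Tr_A[(A^x_a\otimes1)\phi]$. Suppose that for $1\le t<r$ there are operators $\sigma_t(x_{\le t},\alpha)$ with
\[ \bbE_x\sum_{\alpha\text{ of length }t}\Vert\rho^x_\alpha-\sigma_t(x_{\le t},\alpha)\Vert_1\le\delta_t. \]
Then there are causal POVMs whose corresponding operators $\tilde\rho^x_a$ satisfy
\[ \bbE_x\sum_a\Vert\rho^x_a-\tilde\rho^x_a\Vert_1\le2\Vert\ket\phi\Vert\sum_{t<r}\sqrt{2\delta_t}. \]
\end{lemma}
\begin{proof}
For a prefix $\alpha$ of any length, put $\rho_t(\alpha)=\bbE[\rho^x_\alpha\mid x_{\le t}]$. Write $\ket{\sqrt\rho}$ for the canonical purification of $\rho$. For $\alpha$ of length $t-1$ we have $\rho_t(\alpha)=\sum_{a_t}\rho_t(\alpha a_t)$. By Uhlmann's theorem, an isometry on the purifying system, depending only on $x_{\le t}$ and $\alpha$, maps
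\[ \ket{\sqrt{\rho_t(\alpha)}}\ \longmapsto\ \sum_{a_t}\ket{a_t}\ket{\sqrt{\rho_t(\alpha a_t)}}. \]
Alice locally converts $\ket\phi$ into $\ket{\sqrt{\Tr_A\phi}}$. In round $t$ she applies this isometry and outputs $a_t$. This procedure is causal.

Keep her outputs coherently, and compare her vector after round $t$ with $\sum_\alpha\ket\alpha\ket{\sqrt{\rho_t(\alpha)}}$, summed over $\alpha$ of length $t$. After round one they are equal. For $1\le t<r$, convexity gives $\bbE\sum_\alpha\Vert\rho_{t+1}(\alpha)-\rho_t(\alpha)\Vert_1\le2\delta_t$, because both families are within $\delta_t$ of $\sigma_t$. By Fact \ref{fact:qi}, round $t+1$ therefore increases the root-mean-square distance by at most $\sqrt{2\delta_t}$. Finally $\rho_r(a)=\rho^x_a$, and the last inequality of Fact \ref{fact:qi} gives the result.
\end{proof}

Let $\mu$ now be the question distribution of $G_\zeta$. Let $y^{[t]}$ be $y$ with all entries after round $t$ replaced by $\perp$, and write $\perp$ also for $y^{[0]}$. We use three properties of anchoring:
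\begin{enumerate}
\item[(A1)] $y=\perp$ has probability $\zeta$, and this event is independent of $x$;
\item[(A2)] for $t<r$, the distribution of $(x,y^{[t]})$ is at most $\mu/\zeta$ pointwise;
\item[(A3)] $\omega^*(G_\zeta)\le1-\eps/2$.
\end{enumerate}
Fix a strategy for $G_\zeta^n$ with pure state $\ket\psi$, and write $\langle M\rangle=\langle\psi|M|\psi\rangle$. Theorem \ref{thm:anchor} will follow from the next lemma.

\begin{lemma}\label{lem:cond}
Let $C\subsetneq[n]$ and $m=n-|C|$. Suppose that all copies in $C$ are won with probability $p>0$, and put $\beta=(\ln(1/p)+|C|L)/m$. There is an absolute constant $c_0\in(0,1)$ such that, if $\beta\le c_0\zeta^2\eps^4/r^4$, then some copy outside $C$ is lost with probability at least $\eps/4$, conditioned on winning $C$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:anchor}]
Put $\theta=c_0\zeta^2\eps^4/r^4$. If the strategy wins with probability at most $e^{-\theta n/4}$, we are done. Otherwise every $C$ with $|C|\le\theta n/(4L)$ has $m\ge n/2$ and $\beta\le\theta$. Starting from the empty set, use Lemma \ref{lem:cond} to add copies to $C$ until its size exceeds $\theta n/(4L)$. The winning probability is then at most $(1-\eps/4)^{\theta n/(4L)}$.
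\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cond}]
Put $\eta=\sqrt\beta/\zeta\le1$. All implied constants are absolute.

\medskip\noindent\textbf{Setup.}
A \emph{record} $h$ lists questions and winning answers for the copies in $C$. Give it weight $1/p$ times the probability of its questions. The total weight is at most $e^{m\beta}$. Given $h$, and questions $\mathbf x,\mathbf y$ for the other copies, let $A^{\mathbf x}$ and $B^{\mathbf y}$ be the POVM elements for answering as in $h$ on $C$.

The symbol $\int$ denotes the weighted sum over $h$, combined with expectation over all other random choices. Questions outside $C$ always have their original product distribution. Thus $\int\langle A^{\mathbf x}\otimes B^{\mathbf y}\rangle=1$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\pi\ge0,\quad\textstyle\int\pi=1\qquad\Longrightarrow\qquad\int\pi\ln(1/\pi)\le m\beta.
\end{equation}

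Order the copies outside $C$ at random and number them $1,\dots,m$. Choose $\ell$ uniformly among the integers in $[m/3,2m/3+1]$, of which there are at least $m/3$. Copy $\ell$ is the \emph{target}, and it is uniformly distributed outside $C$. Denote its questions by $x,y$. Let $R$ consist of $h$, the ordering, $\ell$, Bob's questions in the copies before $\ell$, and Alice's questions in the copies after $\ell$.

Let $E^x_a$ be the expectation, given $R$ and $x$, of Alice's POVM element for answering as in $h$ on $C$ and answering $a$ in the target. Define $F^y_b$ likewise for Bob, and put $E^x=\sum_aE^x_a$ and $F^y=\sum_bF^y_b$. Given $R,x,y$, the provers' remaining questions are independent. So the probability $\lambda$ of losing the target, conditioned on winning $C$, is
\[ \lambda=\int\sum_{(a,b)\text{ losing for }(x,y)}\langle E^x_a\otimes F^y_b\rangle. \]
Define
\[ \ket{\psi_{xy}}=(\Gamma(E^x)\otimes\Gamma(F^y))\ket\psi,\qquad\text{so that}\qquad\textstyle\int\Vert\ket{\psi_{xy}}\Vert^2=1. \]
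Since $E^x_a\le E^x$, there are POVMs $\{\hat A^x_a\}_a$, depending on $R$, with $\Gamma(E^x)^\dagger\hat A^x_a\Gamma(E^x)=E^x_a$. Choose $\{\hat B^y_b\}_b$ in the same way. On $\ket{\psi_{xy}}$ these measurements give the weights $\langle E^x_a\otimes F^y_b\rangle$. We must remove the dependence of the state on $(x,y)$, and make the measurements causal.

\medskip\noindent\textbf{Step 1: a common state.}
Fix $h$ and the ordering. Let $M_l$ be the expectation of $A^{\mathbf x}$ given Bob's questions in copies $1,\dots,l$ and Alice's questions in the later copies. Given $\mathbf y$, the sequence $M_m,\dots,M_0$ is a martingale with values between $0$ and $1$. Lemma \ref{lem:res} and telescoping give
\begin{align*}
\sum_{l=1}^m\bbE\left\Vert\big((\Gamma(M_{l-1})-\Gamma(M_l))\otimes(B^{\mathbf y})^{1/2}\big)\ket\psi\right\Vert^2
&\le\langle-\varphi(M_m)\otimes B^{\mathbf y}\rangle\\
&\le\pi\ln(1/\pi),
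\end{align*}
where $\pi=\langle M_m\otimes B^{\mathbf y}\rangle$. The first inequality uses $\varphi(M_0)\le0$. The second is Jensen's inequality for the spectral measure of $M_m$ weighted by $B^{\mathbf y}$, which has mass at most $1$.

For $l=\ell$ we have $M_{\ell-1}=E^x$ and $M_\ell=\bar E^y:=\bbE[E^x\mid y]$. Averaging $B^{\mathbf y}$ over Bob's later questions gives $F^y$. Each value of $\ell$ has probability at most $3/m$, so \eqref{eq:jensen} yields the first of the bounds
\begin{align}
\textstyle\int\left\Vert\ket{\psi_{xy}}-(\Gamma(\bar E^y)\otimes\Gamma(F^y))\ket\psi\right\Vert^2&\le3\beta,\label{eq:a}\\
\textstyle\int\left\Vert\ket{\psi_{xy}}-(\Gamma(E^x)\otimes\Gamma(\bar F^x))\ket\psi\right\Vert^2&\le3\beta.\label{eq:b}
\end{align}
Here $\bar F^x=\bbE[F^y\mid x]$. The second bound follows by exchanging the provers and reversing the ordering.

Put $\ket{\phi_R}=(\Gamma(\bar E^\perp)\otimes\Gamma(F^\perp))\ket\psi$. By (A2), we may replace $y$ by any $y^{[t]}$ in \eqref{eq:a} and \eqref{eq:b} at the cost of a factor $1/\zeta$. The second vector in \eqref{eq:b} does not depend on $y$, so we can pass through it from $\ket{\psi_{xy^{[t]}}}$ to $\ket{\psi_{x\perp}}$. Then \eqref{eq:a} takes us to $\ket{\phi_R}$. Hence, for $0\le t\le r$,
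\[ \textstyle\int\Vert\ket{\psi_{xy^{[t]}}}-\ket{\phi_R}\Vert^2=O(\beta/\zeta). \]
By Fact \ref{fact:qi} and Cauchy--Schwarz,
\begin{equation}\label{eq:common}
\textstyle\int\Vert\psi_{xy^{[t]}}-\phi_R\Vert_1=O(\eta),\qquad\int\Vert\ket{\phi_R}\Vert^2=1\pm O(\eta).
\end{equation}

\medskip\noindent\textbf{Step 2: approximate causality.}
Fix $1\le t<r$. Fix $h$, $\ell$, the unordered set $S$ of the first $\ell$ copies, Bob's questions on $S$, and Alice's questions outside $S$. The target is then uniform in $S$. The operator $F:=F^y$ is the same whichever copy of $S$ is the target. Alice's questions in different copies of $S$ are independent.

Let $\boldsymbol\alpha$ denote Alice's answers in the first $t$ rounds of all copies outside $C$. Let $A^{\mathbf x}_{\boldsymbol\alpha}$ be the POVM element for these answers, and let $A^{\mathbf x}_{h,\boldsymbol\alpha}\le A^{\mathbf x}_{\boldsymbol\alpha}$ be the element that also requires the answers of $h$ on $C$. Define the classical-quantum operator
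\[ \sigma=\sum_{\mathbf x_S,\boldsymbol\alpha}\Pr[\mathbf x_S\mid\mathbf y_S]\;\state{\mathbf x_S,\boldsymbol\alpha}\otimes F^{1/2}\,\Tr_A[(A^{\mathbf x}_{h,\boldsymbol\alpha}\otimes1)\psi]\,F^{1/2}. \]
Define $\xi$ in the same way with $A^{\mathbf x}_{\boldsymbol\alpha}$ in place of $A^{\mathbf x}_{h,\boldsymbol\alpha}$. Then $\sigma\le\xi$ and $\Tr\xi\le1$. Put $\pi=\Tr\sigma$, so that $\int\pi=1$; terms with $\pi=0$ may be ignored. By Fact \ref{fact:qi}, the normalized states satisfy $\sfS(\hat\sigma\Vert\hat\xi)\le\ln(1/\pi)$.

For $j\in S$, let $X_j$ be Alice's questions in copy $j$ after round $t$. Let $\nu_j$ be their original conditional distribution, given her earlier questions and Bob's questions in that copy. Let $Z$ consist of all registers other than the $X_j$. Let $Z_j$ be the part of $Z$ consisting of her first $t$ questions and answers in copy $j$, together with Bob's system.

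Causality of the repeated strategy says that $A^{\mathbf x}_{\boldsymbol\alpha}$ does not depend on the $X_j$. So $\hat\xi$ is obtained from $\hat\xi_Z$ by drawing each $X_j$ independently from $\nu_j$. Writing $\mathsf H$ for entropy in $\hat\sigma$, and using strong subadditivity,
\begin{align*}
\ln(1/\pi)&\ge-\mathsf H((X_j)_{j\in S}\mid Z)-\sum_{j\in S}\bbE_{\hat\sigma}\ln\nu_j\\
&\ge\sum_{j\in S}\big(-\mathsf H(X_j\mid Z_j)-\bbE_{\hat\sigma}\ln\nu_j\big)
=\sum_{j\in S}\sfS\big(\hat\sigma_{X_jZ_j}\,\Vert\,\nu_j\hat\sigma_{Z_j}\big).
\end{align*}
By Pinsker's inequality, the average over $j\in S$ of $\Vert\sigma_{X_jZ_j}-\nu_j\sigma_{Z_j}\Vert_1$ is at most $\pi\sqrt{2\ln(1/\pi)/\ell}$. Since $\ell\ge m/3$, Jensen's inequality and \eqref{eq:jensen} bound the integral of this quantity by $\sqrt{6\beta}$.

For $\alpha$ of length $t$, put
\[ \rho^{xy}_\alpha=\Tr_A[(\hat A^x_\alpha\otimes1)\psi_{xy}]=\Gamma(F^y)\,\Tr_A[(E^x_\alpha\otimes1)\psi]\,\Gamma(F^y)^\dagger. \]
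Since $\Gamma(F)$ is $F^{1/2}$ followed by a partial isometry, we have shown that
\begin{equation}\label{eq:ca}
\int\sum_\alpha\left\Vert\rho^{xy}_\alpha-\bbE[\rho^{xy}_\alpha\mid R,x_{\le t},y]\right\Vert_1\le\sqrt{6\beta}.
\end{equation}
The set of copies $\ell,\dots,m$ also has size at least $m/3$. So the symmetric argument gives, for $\chi^{xy}_\gamma=\Tr_B[(1\otimes\hat B^y_\gamma)\psi_{xy}]$ and $\gamma$ of length $t$,
\begin{equation}\label{eq:cb}
\int\sum_\gamma\left\Vert\chi^{xy}_\gamma-\bbE[\chi^{xy}_\gamma\mid R,x,y_{\le t}]\right\Vert_1\le\sqrt{6\beta}.
\end{equation}

Restrict \eqref{eq:ca} to $y=\perp$, using (A1), and replace $\psi_{x\perp}$ by $\phi_R$, using \eqref{eq:common}. It follows that the POVMs $\hat A^x$ satisfy the hypothesis of Lemma \ref{lem:round} on $\ket{\phi_R}$, with errors $\delta_t(R)$ such that $\int\delta_t(R)=O(\eta)$.

For Bob, apply \eqref{eq:cb} both to $(x,y)$ and, using (A2), to $(x,y^{[t]})$. The conditional expectation is the same in the two cases. Hence $\int\sum_\gamma\Vert\chi^{xy}_\gamma-\chi^{xy^{[t]}}_\gamma\Vert_1=O(\eta)$, and \eqref{eq:common} gives
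\[ \int\sum_\gamma\left\Vert\Tr_B[(1\otimes\hat B^y_\gamma)\phi_R]-\Tr_B[(1\otimes\hat B^{y^{[t]}}_\gamma)\phi_R]\right\Vert_1=O(\eta). \]
The second operator depends on $y$ only through $y_{\le t}$. So Bob's POVMs satisfy the hypothesis of Lemma \ref{lem:round} with the same bound.

\medskip\noindent\textbf{Step 3: a strategy for one copy.}
By \eqref{eq:common}, the POVMs $\hat A,\hat B$ on $\ket{\phi_R}$ have integrated losing weight at most $\lambda+O(\eta)$. For each $R$, replace $\hat A$ and then $\hat B$ by the causal POVMs of Lemma \ref{lem:round}. That lemma controls the entire state of the other prover, so each replacement is valid whatever the other prover measures. By Cauchy--Schwarz, the integrated losing weight grows by $O(r\sqrt\eta)$.

For each $R$ with $\ket{\phi_R}\ne0$, normalizing $\ket{\phi_R}$ now gives a legal strategy for $G_\zeta$. By (A3),
\[ \lambda+O(r\sqrt\eta)\ \ge\ \frac\eps2\int\Vert\ket{\phi_R}\Vert^2\ \ge\ \frac\eps2-O(\eta). \]
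The hypothesis on $\beta$ gives $r\sqrt\eta\le c_0^{1/4}\eps$. So $\lambda\ge\eps/4$ for a sufficiently small $c_0$. As $\lambda$ is an average over the copies outside $C$, the lemma follows.
\end{proof}

\end{document}
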